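\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\env}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Shannon orbit equivalence of Bernoulli shifts]
{Random trees of finite length and Shannon orbit equivalence of Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two Bernoulli shifts of a finitely generated free group are
Shannon orbit equivalent only if they are isomorphic. The same holds for
every infinite finitely generated group carrying an invariant random
spanning tree of finite mean length, for instance for virtually free groups,
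surface groups and free products of amenable groups. This settles the case
of free groups, which was left open by the work of D.~Kerr and H.~Li.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies how much of the entropy of a Bernoulli shift survives
when its orbits are parametrised by a second action. Suppose that two
countable groups $G$ and $\Gamma$ act freely on a probability space
$(X,\mu)$, preserving the measure and with the same orbits. Then each
$w\in\Gamma$ moves a point $x$ by some element $c(x,w)\in G$, and each
$g\in G$ moves it by some $d(x,g)\in\Gamma$. The cocycle $c$ is called
\emph{Shannon} if the random variable $c(\cdot,w)$ has finite entropy for
every $w$. Following~\cite{KL21}, two actions are \emph{Shannon orbit
equivalent} if they can be put on the same orbits so that $c$ and $d$ are
both Shannon. Bounded and integrable cocycles are
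Shannon~\cite[Lemma~2.1]{Aus16}, but the Shannon condition involves no
metric: such a cocycle is cheap to describe, and yet its values can be
enormously long.

An \emph{invariant random tree} on $\Gamma$ is a random tree with vertex
set $\Gamma$ whose law is invariant under translations. When $\Gamma$ is
finitely generated, the \emph{length} of such a tree is the expected total
word length of the edges at the identity (Definition~\ref{d:tree}). The
Cayley tree of a free group is the basic example. We prove the following.

\begin{teo}[Entropy bound]\label{t:main}
Let $(X,\mu)=(K,\kappa)^G$ be a non-trivial Bernoulli shift of a countably
infinite group $G$. Let $\Gamma$ be a finitely generated group carrying an
invariant random tree of finite length. Suppose that $\Gamma$ acts freely
on $X$ with the same orbits as $G$, and that the cocycle
$c:X\times\Gamma\to G$ is Shannon. Then every countable generating
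partition $\rho$ for the action of $\Gamma$ satisfies
$H(\rho)\geq H(\kappa)$.
\end{teo}

In other words:

\medskip
\noindent\emph{The Rokhlin entropy of the action of $\Gamma$ is at least
the base entropy of the Bernoulli shift.}
\medskip

Here $H(\kappa)$ may be infinite, and nothing is assumed about the inverse
cocycle $d$. Using the theorem in both directions gives a classification.

\begin{cor}\label{c:rigid}
Let $G$ and $\Gamma$ be infinite finitely generated groups carrying
invariant random trees of finite length. If a non-trivial Bernoulli shift
of $G$ is Shannon orbit equivalent to a Bernoulli shift of $\Gamma$, then
the two base entropies are equal.
\end{cor}

\begin{cor}\label{c:free}
Two non-trivial Bernoulli shifts of an infinite finitely generated free
group are Shannon orbit equivalent if and only if they are isomorphic. The
same is true for every infinite group obtained from finitely generated
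amenable groups and closed surface groups by finitely many free products
and passages to finite-index overgroups.
\end{cor}

Some restriction on the cocycles is needed, since L.~Bowen~\cite{Bow11}
showed that all non-trivial Bernoulli shifts of a free group are orbit
equivalent. T.~Austin~\cite{Aus16} proved that integrable orbit
equivalence preserves entropy for finitely generated amenable groups, and
asked what happens beyond amenability (see also~\cite[\S4.6.3]{Bow20}).
Kerr and Li classified Bernoulli shifts up to Shannon orbit equivalence for
sofic groups with a w-normal amenable subgroup that is neither locally
finite nor virtually cyclic~\cite{KL21}, and then for all amenable groups
that are not locally finite~\cite{KL24}. Outside the amenable case their
method rests on a sparse connectivity property, and they show that free
groups do not have it. For free groups the closest earlier result is due to
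Bowen and Y.~F.~Lin~\cite{BL22}. They prove that the $f$-invariant is
preserved by \emph{bounded} orbit equivalence, which gives the first
sentence of Corollary~\ref{c:free} when each $c(\cdot,w)$ and $d(\cdot,g)$
takes finitely many values. For amenable groups Corollary~\ref{c:free} is
contained in~\cite{KL24}.

For $\Gamma=\mathbb Z$ the reason for Theorem~\ref{t:main} is simple: an
orbit segment of length $n$, together with its cocycle values, reveals $n$
independent coordinates. In a non-amenable group this observation is not
enough, because boundaries are not negligible. Our strategy loosely resembles the proof of
S.~Francaviglia's length compactness theorem for automorphisms of free
groups~\cite{Fra09}. There a change of basis is tested against the uniform
measure, for which cylinders can be weighed exactly. Invariance turns these
weights into a count of translates, and a bound on the mean length, after a
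recentring, keeps mass from escaping to infinity. We treat an orbit
equivalence as a random change of basis and argue similarly with information
in place of mass. No result of~\cite{Fra09} is used.

The count is carried out with the functional that defines Bowen's
$f$-invariant~\cite{Bow10a,Bow10c}, in a version for random forests; compare
the entropy of Bordenave and Caputo~\cite{BC15}. On a \emph{fixed} tree,
lower bounds for this functional on factors of independent processes are
well known~\cite{Bow10b,BGH19,CHV20}, and the idea of comparing the vertices
and the edges that see a given variable comes from that setting. The
difficulty here is that the position of the tree in $G$ depends on the very
variables whose entropy is being counted. The last section gives some
extensions, among them a lower bound for the $f$-invariant itself.

\begin{remark}
Independence of the coordinates is essential to the proof. We do not show
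that the $f$-invariant is preserved by Shannon orbit equivalence for
\emph{arbitrary} actions of free groups.
\end{remark}

\section{Notation}

The following conventions hold throughout.
\begin{itemize}
\item Groups act on the right, by measure-preserving maps, and null sets
are ignored. If $\varphi$ is a function and $v$ a group element, then
$\varphi_v(\omega)=\varphi(\omega v)$.
\item $X=K^G$, $\mu=\kappa^G$ and $(xg)(g')=x(gg')$. The action of $\Gamma$
on $X$ is written $x\star w$, so that $x\star w=x\,c(x,w)$ and
$xg=x\star d(x,g)$. By freeness,
\[
c(x,ww')=c(x,w)\,c(x\star w,w'),\qquad d(x,gg')=d(x,g)\,d(xg,g'),
\]
and $d(x,c(x,w))=w$.
\item $|w|$ is the word length of $w$ for a fixed finite generating set of
$\Gamma$.
\item A \emph{variable} is a measurable function with countably many
values. We identify it with the partition it defines, and $H$ denotes
Shannon entropy. The base entropy $H(\kappa)$ is the supremum of $H(\zeta)$
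over the finite-valued functions $\zeta$ of the coordinate $x(1)$.
\item Each probability space below comes with an invariant
$\sigma$-algebra $\env$, called the \emph{environment}. We say that
$\varphi$ \emph{determines} $\psi$ if $\psi$ is measurable with respect to
$\varphi$ and $\env$ together.
\item The \emph{information} $\iota(\varphi)$ of a variable is the function
equal to $-\log\P(\varphi=a\mid\env)$ on $\{\varphi=a\}$. Thus
$\E\,\iota(\varphi)=H(\varphi\mid\env)$ and
$\iota(\varphi_v)=\iota(\varphi)_v$. Variables that determine each other
have the same information.
\end{itemize}

\section{Definitions and preliminary facts}

Here we introduce random trees and forests, and the functional with which
we measure a variable along a forest. Proofs of the routine facts are
collected in Appendix~\ref{a}.

\begin{defi}[Random trees and their lengths]\label{d:tree}
Let $Y$ be the space of trees with vertex set $\Gamma$, and let $yw$ be the
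translate of $y\in Y$ by $w^{-1}$ on the left. An \emph{invariant random
tree} is an invariant probability measure $\nu$ on $Y$. If $N(y)$ is the set
of neighbours of $1$ in $y$, the \emph{length} of $\nu$ is
\[
\int_Y\sum_{w\in N(y)}|w|\,d\nu(y).
\]
\end{defi}

Whether the length is finite does not depend on the generating set.

\begin{prop}\label{p:examples}
Finitely generated amenable groups and closed surface groups carry
invariant random trees of finite length. The property passes to free
products of two groups and to finite-index overgroups.
\end{prop}

In the rest of this section a countable group $L$ acts on a probability
space $(\Omega,\P)$ with environment $\env$.

\begin{defi}[Invariant forests]
An \emph{invariant forest} is a measurable map $N$ from $\Omega$ to the
subsets of a fixed finite subset of $L\setminus\{1\}$, such that
\[
v\in N(\omega)\iff v^{-1}\in N(\omega v),
\]
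and such that the graph on $L$ joining $u$ to $uv$ for $v\in N(\omega u)$
almost surely has no cycles.
\end{defi}

Distances and balls in $L$ always refer to this graph. Invariance of $\P$
gives the \emph{mass transport principle}
\begin{equation}\label{e:mtp}
\E\sum_{v\in L}m(\omega,v)=\E\sum_{v\in L}m(\omega v,v^{-1})
\end{equation}
whenever $\E\sum_v|m(\omega,v)|<\infty$. It says that the identity sends,
on average, as much mass as it receives.

\begin{defi}[Markings and the functional $\Phi$]
A \emph{marking} of $N$ is a variable of finite entropy that determines
$N$. If two variables $\varphi,\psi$ of finite entropy each determine the
event $\{v\in N\}$, we put
\[
J_v(\varphi,\psi)=\E\Big[\one_{v\in N}\big(\iota(\varphi)+\iota(\psi)
-\iota(\varphi,\psi)\big)\Big].
\]
For a marking $\beta$ we put
\[
\Phi(\beta)=H(\beta\mid\env)-\frac12\sum_{v\in L}J_v(\beta,\beta_v).
\]
We denote by $\beta^m$ the marking that lists the pairs $(v,\beta_v)$ for
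$v$ in the ball of radius $m$ about $1$.
\end{defi}

For the Cayley tree of a free group and the trivial environment, $\Phi$ is
Bowen's functional, and the next lemma is his~\cite{Bow10a,Bow10c}.

\begin{lemma}\label{l:basic}
$J_v(\varphi,\psi)$ is non-negative, and it does not decrease when
$\varphi$ or $\psi$ is replaced by a variable that determines it.
Moreover, for every marking $\beta$:
\begin{enumerate}
\item $\Phi(\beta)\leq H(\beta\mid\env)$;
\item $\Phi(\beta,\eta)\leq\Phi(\beta)+H(\eta\mid\beta,\env)$ for every
variable $\eta$ of finite entropy;
\item if $\beta$ determines a variable $\delta$ of finite entropy, and
$\beta^+$ consists of $\beta$ and the list $(v,\delta_v)_{v\in N}$, then
$\Phi(\beta^+)\leq\Phi(\beta)$.
\end{enumerate}
\end{lemma}

\begin{cor}\label{c:recode}
The sequence $\Phi(\beta^m)$ is non-increasing. If $\beta$ and $\gamma$ are
markings such that $\gamma^k$ determines $\beta$ and $\beta^k$ determines
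$\gamma$, then $\Phi(\beta^{2k})\leq\Phi(\gamma)$.
\end{cor}
\begin{proof}
The first claim is Lemma~\ref{l:basic}(3) for the marking $\beta^m$, with
$\delta=\beta^m$. For the second, apply the same inequality to the marking
$(\gamma^k,\beta^m)$, again with $\delta=\beta^m$. This gives
\[
\Phi(\gamma)\geq\Phi(\gamma^k)=\Phi(\gamma^k,\beta^0)\geq
\Phi(\gamma^k,\beta^1)\geq\dots\geq\Phi(\gamma^k,\beta^{2k}).
\]
The last term is $\Phi(\beta^{2k})$, because $\beta^{2k}$ determines
$\gamma^k$.
\end{proof}

\section{Proofs of the main results}

\noindent\emph{Outline of the proof of Theorem~\ref{t:main}.}
We may assume $H(\rho)<\infty$. Fix a finite-valued function $\zeta$ of
$x(1)$. We have to show that $H(\zeta)\leq H(\rho)$.

\medskip
\noindent\emph{Step 1.} We lay a random tree of $\Gamma$, independent of
$x$, on the orbits. Since its length is finite, we can enlarge $\rho$ to a
marking $\alpha$ that records $\zeta$ and the cocycle along the edges, with
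$\Phi(\alpha)$ at most slightly larger than $H(\rho)$
(Lemma~\ref{l:length}).

\medskip
\noindent\emph{Step 2.} This is the main step. Suppose that a marking
determines $\zeta$ and reads only finitely many coordinates of $x$, and that
the trees of the forest inject into $G$. Weighing cylinders, we show that
$\Phi$ is then at least $H(\zeta)$ (Lemmas~\ref{l:count} and~\ref{l:core}).

\medskip
\noindent\emph{Step 3.} We approximate $\alpha$ by such markings. A second
random tree, this time on $G$, allows injectivity to be checked by reading
finitely many coordinates (Lemmas~\ref{l:trunc} and~\ref{l:local}).

\medskip
We now give the details. Let $\nu$ be an invariant random tree on $\Gamma$.
The group $\Gamma$ acts on $(X\times Y,\mu\times\nu)$ by
$(x,y)w=(x\star w,yw)$, and we take as environment the $\sigma$-algebra
generated by $y$. For a finite symmetric set
$W\subset\Gamma\setminus\{1\}$, the map $N(y)\cap W$ is an invariant forest.
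We write $\Phi_W$ for its functional. Every variable of finite entropy is a
marking of this forest. Put
\[
M_W(x,y)=\{(c(x,w),w):w\in N(y)\cap W\}\subset G\times\Gamma .
\]
This is a variable of finite entropy, since $c$ is Shannon.

\begin{lemma}\label{l:length}
Suppose that $\nu$ has finite length. Let $W_m$ be finite symmetric sets
increasing to $\Gamma\setminus\{1\}$, and let
$\alpha(m)=(\rho^m,\zeta,M_{W_m})$, where $\rho^m$ is formed in the forest
$N(y)\cap W_m$. Then
\[
\Phi_{W_m}(\alpha(m))\leq\Phi_{W_m}(\rho^m)+\varepsilon_m
\leq H(\rho)+\varepsilon_m,\qquad\text{with }\varepsilon_m\to0.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{l:basic} and Corollary~\ref{c:recode}, both inequalities hold
with $\varepsilon_m=H(\zeta,M_{W_m}\mid\rho^m,\env)$. Let
$D_m(y)\subset\Gamma$ be the ball of radius $m$ about $1$ in the forest. For
fixed $y$, the variable $\rho^m$ is $\rho_{D_m(y)}=(\rho_w)_{w\in D_m(y)}$.
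Since $x$ and $y$ are independent,
\[
\varepsilon_m\leq\int_Y\Big(H\big(\zeta\mid\rho_{D_m(y)}\big)+
\sum_{w\in N(y)}H\big(c(\cdot,w)\mid\rho_{D_m(y)}\big)\Big)\,d\nu(y).
\]
The sets $D_m(y)$ increase to $\Gamma$, because $y$ is connected. As $\rho$
generates, each of these conditional entropies tends to $0$. By the cocycle
identity there is a constant $C$ with $H(c(\cdot,w))\leq C|w|$ for all $w$.
Hence
\begin{equation}\label{e:finite}
\int_Y\sum_{w\in N(y)}H(c(\cdot,w))\,d\nu(y)<\infty,
\end{equation}
and dominated convergence gives $\varepsilon_m\to0$.
\end{proof}

The length of $\nu$ will not be used again. For Step~2 we isolate the
situation in which cylinders can be weighed.

\begin{defi}\label{d:local}
Let $\pi:L\to G$ be a homomorphism, and let $L$ act on a probability space
$Z$. Let $L$ act on $\Omega=X\times Z$, with the product measure, by
$(x,z)v=(x\pi(v),zv)$, and let $\env$ be generated by $z$. A marking
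$\gamma$ of an invariant forest on $\Omega$ is \emph{local} if:
\begin{enumerate}
\item $\pi$ is injective on every component of the forest;
\item there are a finite-valued function $\xi$ of $x(1)$, of which $\zeta$
is a function, and a finite set $B\subset G$ containing $1$, such that
$\beta=(\xi_g)_{g\in B}$ determines $\gamma$;
\item $\gamma$ determines $\zeta$.
\end{enumerate}
\end{defi}

Fix a local marking $\gamma$, with $\xi$, $B$ and $\beta$ as above. Then
$\beta$ is a marking as well, and $\beta_v$ lists the values $\xi_g$ for
$g\in\pi(v)B$. The $\xi_g$ are independent of one another and of $\env$. We
write $\iota_g=\iota(\xi_g)$; these functions are non-negative and uniformly
bounded.

Order $B$ linearly, with $1$ first. Given $g\in G$ and a component
$\mathcal K$ of the forest, consider the set
\[
R(g,\mathcal K)=\{u\in\mathcal K:g\in\pi(u)B\}.
\]
By injectivity, the elements $\pi(u)^{-1}g\in B$, for
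$u\in R(g,\mathcal K)$, are distinct. So this set is finite. If it is not
empty, we call the vertex $u$ for which $\pi(u)^{-1}g$ comes first the
\emph{owner} of $g$ in $\mathcal K$. This rule is equivariant. Let
$O\subset B$ be the random set of the elements owned by the vertex $1$.

\begin{lemma}\label{l:count}
For every $m$ we have $\Phi(\beta^m)\geq\E\sum_{g\in O}\iota_g$.
\end{lemma}
\begin{proof}
For a vertex $v$, let $\Lambda_v\subset G$ be the union of the sets
$\pi(u)B$ over the ball of radius $m$ about $v$. Fix $(x,z)$. We claim that
the set of all $x'$ with $\beta^m(x',z)=\beta^m(x,z)$ is the cylinder
\[
\{x':\xi_g(x')=\xi_g(x)\text{ for all }g\in\Lambda_1\}.
\]
One inclusion is clear. Conversely, let $x'$ lie in the cylinder. The
neighbours of a vertex $u$ are determined by $\beta_u$ and $z$. So, by
induction on the radius, the two balls have the same vertices and the same
labels. This proves the claim.

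The same holds at every vertex $v$, and the intersection of two cylinders
through $x$ is the cylinder on the union of their supports. By
independence,
\[
\iota(\beta^m)=\sum_{g\in\Lambda_1}\iota_g,\qquad
\iota\big((\beta^m)_v\big)=\sum_{g\in\Lambda_v}\iota_g,\qquad
\iota\big(\beta^m,(\beta^m)_v\big)=\sum_{g\in\Lambda_1\cup\Lambda_v}\iota_g.
\]
These are pointwise identities, so it does not matter that the sets
$\Lambda_v$ depend on $x$. Let $\deg_g(v)$ be the number of neighbours $u$
of $v$ with $g\in\Lambda_u$. We obtain
\begin{equation}\label{e:sent}
\Phi(\beta^m)=\E\sum_{g\in\Lambda_1}\iota_g\Big(1-\tfrac12\deg_g(1)\Big).
\end{equation}

Let each vertex $v$ send, for each $g\in\Lambda_v$, the mass
$\iota_g(1-\frac12\deg_g(v))$ to the owner of $g$ in the component of $v$.
The total absolute mass sent by a vertex is bounded, so~\eqref{e:mtp}
applies. The expected mass sent by $1$ is~\eqref{e:sent}.

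Now let $g\in O$, and let $\mathcal K$ be the component of $1$. The set
$U=\{v\in\mathcal K:g\in\Lambda_v\}$ is the $m$-neighbourhood of
$R(g,\mathcal K)$. It therefore spans a finite, non-empty forest, in which
$v$ has degree $\deg_g(v)$. The sum of $1-\frac12\deg_g(v)$ over $U$ is the
number of vertices of this forest minus the number of its edges, which is
at least $1$. Thus the vertex $1$ receives at least $\iota_g$ on account of
each $g\in O$, and it receives nothing else.
\end{proof}

Lemma~\ref{l:count} concerns $\beta$, which may carry much more information
than $\gamma$. The surplus is exactly what it costs to store each
coordinate once in each component, at its owner.

\begin{lemma}\label{l:core}
Every local marking $\gamma$ satisfies $\Phi(\gamma)\geq H(\zeta)$.
\end{lemma}
\begin{proof}
For $n\geq1$, let $O_n$ be the set of those $g\in B$ for which there is no
vertex $u$ within distance $n$ of $1$ such that $\pi(u)^{-1}g$ belongs to
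$B$ and precedes $g$. The sets $O_n$ contain $1$ and decrease to $O$, and
$\gamma^n$ determines $O_n$. Let $\eta$ be the list $(g,\xi_g)_{g\in O_n}$.

Given $\gamma^n$ and $\env$, we know $O_n$ and $\zeta$. Consider the law on
lists indexed by $O_n$ under which the entries are independent copies of
$\xi$, the entry at $1$ being conditioned on the known value of $\zeta$. It
gives the true list $\eta$ the probability
$\exp(\iota(\zeta)-\sum_{g\in O_n}\iota_g)$. Since entropy is at most
cross-entropy,
\begin{equation}\label{e:cost}
H(\eta\mid\gamma^n,\env)\leq\E\sum_{g\in O_n}\iota_g-H(\zeta).
\end{equation}

Put $\theta=(\gamma^n,\eta)$ and $k=n|B|$. Clearly $\beta^n$ determines
$\theta$. We check that $\theta^k$ determines $\beta$. Let $g\in B$. If
$g\in O_n$, then $\eta$ lists $\xi_g$. If not, move to a vertex $u$ within
distance $n$ for which $\pi(u)^{-1}g\in B$ precedes $g$, and repeat the
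procedure from $u$. Each move goes down in the order of $B$. After fewer
than $|B|$ moves we reach a vertex $u$ with $\pi(u)^{-1}g\in(O_n)_u$, and
then $\eta_u$ lists $\xi_g$.

By Corollary~\ref{c:recode} and Lemma~\ref{l:count},
$\Phi(\theta)\geq\Phi(\beta^{2k})\geq\E\sum_{g\in O}\iota_g$. Using
Lemma~\ref{l:basic}(2) and~\eqref{e:cost}, we get
\[
\Phi(\gamma)\geq\Phi(\gamma^n)\geq\Phi(\theta)-H(\eta\mid\gamma^n,\env)
\geq H(\zeta)-\E\sum_{g\in O_n\setminus O}\iota_g .
\]
The last term tends to $0$ as $n\to\infty$.
\end{proof}

We turn to Step~3. First we observe that $G$ carries an invariant random
tree. Given $(x,y)$, transport the tree $y$ to $G$ by the bijection
$w\mapsto c(x,w)$. The formula $(x,y)g=(xg,y\,d(x,g))$ defines an action of
$G$ preserving $\mu\times\nu$, and by the cocycle identity the transported
tree depends equivariantly on $(x,y)$. So its law is a $G$-invariant
measure on the space $T$ of trees with vertex set $G$.

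From now on $L=G\times\Gamma$, the map $\pi$ is the first projection, and
$\Omega=X\times Y\times T$ carries the \emph{product} measure, with
\[
(x,y,t)(g,w)=(xg,\,yw,\,tg).
\]
The environment is generated by $(y,t)$. This is the setting of
Definition~\ref{d:local}, with $Z=Y\times T$. The following observation will
provide forests.

\medskip
\noindent$(*)$ \emph{Consider a graph on $L$ such that the second projection
sends edges to edges of $y$, and distinct edges at a vertex to distinct
edges. Then the graph has no cycles.}
\medskip

\noindent Indeed, a cycle would project to a closed path without
backtracking in the tree $y$.

Fix a finite symmetric $W\subset\Gamma\setminus\{1\}$ and a variable
$\alpha:X\times Y\to A$ of finite entropy, of which $\zeta$ and $M_W$ are
functions. Write $M_W=M(\alpha)$. We may assume that each set $M(a)$
contains at most one pair $(g,w)$ for each $w$. We also view $\alpha$ as a
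function on $\Omega$. If $v=(g,w)\in M(\alpha)$, then $xg=x\star w$. In that
case $\alpha_v$ equals $\alpha_w=\alpha(x\star w,yw)$, and
$v^{-1}\in M(\alpha_v)$.

For a finite set $A_0\subset A$, let $\bar\alpha$ be equal to $\alpha$ when
$\alpha\in A_0$, and to a new symbol otherwise. Put
\[
\bar N=\{v\in M(\alpha):\alpha\in A_0,\ \alpha_v\in A_0\},\qquad
\bar\gamma=(\zeta,\bar\alpha,\bar N).
\]
By $(*)$, $\bar N$ is an invariant forest on $\Omega$, and $\bar\gamma$ is a
finite-valued marking of it.

\begin{lemma}\label{l:trunc}
As $A_0$ increases to $A$, we have
$\limsup\Phi(\bar\gamma)\leq\Phi_W(\alpha)$.
\end{lemma}
\begin{proof}
The variables $\alpha$ and $\bar\gamma$ do not depend on $t$, so
conditioning on $t$ has no effect. Given $\alpha$, the set $\bar N$ is
specified by its projection to $W$. This projection takes at most $2^{|W|}$
values, and it equals the projection of $M(\alpha)$ with probability tending
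to $1$. Hence $H(\bar N\mid\alpha)\to0$, and
\[
H(\bar\gamma\mid\env)\leq H(\alpha\mid\env)+o(1).
\]

Next fix $v=(g,w)$, and let $C=\{v\in\bar N\}$. Put
$\varphi=(\bar\alpha,\one_C)$ and $\psi=(\bar\alpha_v,\one_C)$. By
Lemma~\ref{l:basic}, $J_v(\bar\gamma,\bar\gamma_v)\geq J_v(\varphi,\psi)$.
On $C$, the atoms of $\varphi$ and $\psi$ are contained in those of
$\alpha$ and $\alpha_v$. The atom of $(\varphi,\psi)$ equals that of
$(\alpha,\alpha_v)$, which is also the atom of $(\alpha,\alpha_w)$, since
the value of $\alpha$ forces $c(x,w)=g$. So on $C$ we have
\[
\iota(\varphi)\geq\iota(\alpha),\qquad
\iota(\psi)\geq\iota(\alpha_w),\qquad
\iota(\varphi,\psi)=\iota(\alpha,\alpha_w),
\]
where the right-hand sides are computed on $X\times Y$. For fixed $w\in W$
and varying $g$, the events $C$ partition
$C_w=\{w\in N(y),\ \alpha\in A_0,\ \alpha_w\in A_0\}$. Therefore
\[
\sum_{g\in G}J_{(g,w)}(\bar\gamma,\bar\gamma_{(g,w)})\geq
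\E\Big[\one_{C_w}\big(\iota(\alpha)+\iota(\alpha_w)
-\iota(\alpha,\alpha_w)\big)\Big].
\]
By dominated convergence, the right-hand side tends to the term
$J_w(\alpha,\alpha_w)$ of $\Phi_W(\alpha)$. Summing over $w\in W$ proves
the lemma.
\end{proof}

It is easy to approximate $\bar\gamma$ by variables that read finitely many
coordinates. However, rare errors could then bring two far apart vertices
of one component to the same place in $G$. The tree $t$ serves to rule this
out.

\begin{lemma}\label{l:local}
For every finite $A_0$ we have $\Phi(\bar\gamma)\geq H(\zeta)$.
\end{lemma}
\begin{proof}
Let $\xi^{(j)}$ be finer and finer finite-valued functions of $x(1)$ that
refine $\zeta$ and together generate the $\sigma$-algebra of $K$. Let $B_j$
be finite sets containing $1$ and increasing to $G$. By martingale
convergence we can choose:
\begin{itemize}
\item variables $\alpha^{(j)}$, with the same finite set of values as
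$\bar\alpha$, that depend only on $y$ and $(\xi^{(j)}_g)_{g\in B_j}$ and
converge to $\bar\alpha$ in probability;
\item for each $h\in G$, variables $d^{(j)}(x,h)\in\Gamma$ that depend only
on $(\xi^{(j)}_g)_{g\in B_j}$ and converge to $d(x,h)$ in probability.
\end{itemize}
For $h,h'\in G$ put $\delta(h,h')=d^{(j)}(xh,h^{-1}h')$. Let $N^{(j)}$ be the
set of those $v=(g,w)$ that pass the following two tests.
\begin{enumerate}
\item[(a)] We have $w\in N(y)$, both $\alpha^{(j)}$ and $\alpha^{(j)}_v$ lie
in $A_0$, and $v\in M(\alpha^{(j)})$ and $v^{-1}\in M(\alpha^{(j)}_v)$.
\item[(b)] The geodesic $1=h_0,h_1,\dots,h_l=g$ of the tree $t$ lies in
$B_j\cap gB_j$, it satisfies
$\delta(h_i,h_{i-1})=\delta(h_{i-1},h_i)^{-1}$ for $1\leq i\leq l$, and
\[
\delta(h_0,h_1)\,\delta(h_1,h_2)\cdots\delta(h_{l-1},h_l)=w .
\]
\end{enumerate}
Each test is passed by $v$ at $\omega$ if and only if it is passed by
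$v^{-1}$ at $\omega v$. By (a) and $(*)$, $N^{(j)}$ is an invariant forest,
with values in the subsets of the finite set $\bigcup_{a\in A_0}M(a)$. We
claim that
\[
\gamma^{(j)}=(\zeta,\alpha^{(j)},N^{(j)})
\]
is a local marking. Given $y$ and $t$, the tests read $\xi^{(j)}_g$ only for
$g$ in a fixed finite set. So conditions (2) and (3) of
Definition~\ref{d:local} hold.

To check (1), take a path of the forest from $(g,w)$ to $(g',w')$.
Concatenate the geodesics given by (b) for its edges. We get a path in $t$
from $g$ to $g'$, along which the product of the values of $\delta$ is
$w^{-1}w'$. On each edge of this path, reversing the orientation inverts
$\delta$, so deleting a backtrack does not change the product. If $g=g'$,
the path is closed in a tree, and can be reduced to a point by deleting
backtracks. Hence $w=w'$. This proves the claim, and Lemma~\ref{l:core}
gives $\Phi(\gamma^{(j)})\geq H(\zeta)$.

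It remains to let $j\to\infty$. For each $v=(g,w)$, the indicator of test
(a) converges in probability to that of $\{v\in\bar N\}$. On the latter
event $g=c(x,w)$. With $d$ in place of $d^{(j)}$, the identities in (b) then
follow from the cocycle identity and $d(x,c(x,w))=w$. The geodesic from $1$
to $g$ is finite and does not depend on $j$. So the probability that
$v\in\bar N$ and (b) fails tends to $0$. Thus $\gamma^{(j)}\to\bar\gamma$ in
probability, and $\Phi(\gamma^{(j)})\to\Phi(\bar\gamma)$ by
Lemma~\ref{l:cont}.
\end{proof}

Lemmas~\ref{l:trunc} and~\ref{l:local} combine into the following
statement, which involves neither $\rho$ nor the length of $\nu$.

\begin{cor}\label{c:key}
Let $\alpha$ be a variable of finite entropy on $X\times Y$, of which
$\zeta$ and $M_W$ are functions. Then $\Phi_W(\alpha)\geq H(\zeta)$.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Corollary~\ref{c:key} to the variables $\alpha(m)$ of
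Lemma~\ref{l:length}. We get $H(\zeta)\leq H(\rho)+\varepsilon_m$ for all
$m$, hence $H(\zeta)\leq H(\rho)$. Now take the supremum over $\zeta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rigid}]
Let $\kappa$ and $\kappa'$ be the bases of the shifts of $G$ and $\Gamma$.
If $H(\kappa')$ is finite, then $\kappa'$ is purely atomic, and the
coordinate at the identity is a countable generating partition for
$\Gamma$, of entropy $H(\kappa')$. So Theorem~\ref{t:main} gives
$H(\kappa)\leq H(\kappa')$, an inequality which is trivial when
$H(\kappa')=\infty$. Exchanging the two groups gives the opposite one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:free}]
By Proposition~\ref{p:examples}, Corollary~\ref{c:rigid} applies to all the
groups in question. Over any countably infinite group, Bernoulli shifts
with equal base entropies are isomorphic~\cite{Sew22}. Conversely, an
isomorphism is a Shannon orbit equivalence.
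\end{proof}

\section{Generalisations}

Finite generation and finite length entered the proof only
through~\eqref{e:finite}. We can therefore take that inequality as the
hypothesis.

\begin{teo}\label{t:general}
Let $(X,\mu)=(K,\kappa)^G$ be a non-trivial Bernoulli shift of a countably
infinite group. Let a countable group $\Gamma$ act freely on $X$ with the
same orbits. Suppose that some invariant random tree $\nu$ on $\Gamma$
satisfies~\eqref{e:finite}. Then every countable generating partition for
$\Gamma$ has entropy at least $H(\kappa)$.
\end{teo}
\begin{proof}
By~\eqref{e:finite}, $c(\cdot,w)$ has finite entropy whenever $w$ belongs to
$N(y)$ with positive probability. So each $M_W$ has finite entropy. The
proof of Lemma~\ref{l:length} goes through, and Corollary~\ref{c:key}
applies as before.
\end{proof}

Condition~\eqref{e:finite} cannot be dropped, even for Shannon cocycles. An
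infinite locally finite group carries invariant random trees, while by a
theorem of Vershik all its non-trivial Bernoulli shifts are boundedly orbit
equivalent (see the introduction of~\cite{KL21}).

For free groups the conclusion can be strengthened. Let $\Gamma$ be free of
finite rank, let $\nu$ be concentrated on its Cayley tree, and let $W$
consist of the basis elements and their inverses. If an action of $\Gamma$
has a generating partition $\rho$ of finite entropy, its $f$-invariant is
$f=\lim_m\Phi_W(\rho^m)$. It does not depend on
$\rho$~\cite{Bow10a,Bow10c}, it is at most $H(\rho)$, and it can be
negative.

\begin{teo}\label{t:f}
Let $X_0$ be a free factor of a Bernoulli shift $(K,\kappa)^G$ of a
countably infinite group. Let a free group $\Gamma$ of finite rank act
freely on $X_0$, with the same orbits as $G$ and with a generating partition
of finite entropy. If the cocycle $c:X_0\times\Gamma\to G$ is Shannon, then
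the action of $\Gamma$ has $f\geq0$. If $X_0$ is the Bernoulli shift itself,
then $f\geq H(\kappa)$.
\end{teo}
\begin{proof}
Let $x\mapsto x_0$ be the factor map. Lift the action of $\Gamma$ to
$X=K^G$ by $x\star w=x\,c(x_0,w)$. The lifted action is free and has the same
orbits as $G$. Let $\rho$ be a generating partition of finite entropy for
$\Gamma$ on $X_0$, viewed on $X$. Let $\zeta$ be constant in the first case,
and any finite-valued function of $x(1)$ in the second. Both $\zeta$ and
$M_W$ are measurable with respect to the translates of $\rho$, so
$H(\zeta,M_W\mid\rho^m)\to0$. By Corollary~\ref{c:key} and
Lemma~\ref{l:basic}(2),
\[
H(\zeta)\leq\Phi_W(\rho^m,\zeta,M_W)\leq
\Phi_W(\rho^m)+H(\zeta,M_W\mid\rho^m).
\]
Letting $m\to\infty$ gives $f\geq H(\zeta)$.
\end{proof}

When the two actions coincide, the first claim is Bowen's theorem that
factors of Bernoulli shifts have non-negative $f$-invariant~\cite{Bow10b}.
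Theorem~\ref{t:f} shows that an action of a free group with negative
$f$-invariant is not even Shannon orbit equivalent to a free factor of a
Bernoulli shift, of any group.

\appendix
\section{}\label{a}

We prove here the auxiliary facts used above.

\begin{proof}[Proof of Proposition~\ref{p:examples}]
Every Cayley graph of a finitely generated amenable group has an invariant
random spanning tree~\cite[Theorem~5.3]{BLPS99}. An infinite closed surface
group has a Cayley graph that embeds properly in the plane. The free uniform
spanning forest of a Cayley graph has invariant law, and that of a proper
plane graph of bounded degree is almost surely connected~\cite{HN19}. All
these trees have finite length.

Given invariant random trees on $\Gamma_1$ and $\Gamma_2$, put independent
copies of them on the left cosets of $\Gamma_1$ and of $\Gamma_2$ in
$\Gamma_1*\Gamma_2$. The incidence graph of these cosets is the Bass--Serre
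tree, so the union is a tree. Its law is invariant, and its length is the
sum of the two lengths.

Finally, let $\Gamma=\bigsqcup_{i=1}^n\Gamma_0r_i$ with $r_1=1$. Extend an
invariant random tree on $\Gamma_0$ by joining each $u\in\Gamma_0$ to
$ur_2,\dots,ur_n$. The result is a $\Gamma_0$-invariant random tree on
$\Gamma$. Averaging its law over the finitely many cosets of $\Gamma_0$
makes it $\Gamma$-invariant, and the length stays finite.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:basic}]
Let $C=\{v\in N\}$ and $p=\P(C\mid\env)$. Since $\varphi$ and $\psi$ each
determine $C$,
\[
J_v(\varphi,\psi)=\E\big[-p\log p+p\,I_C(\varphi;\psi)\big],
\]
where $I_C$ is the mutual information for the law conditioned on $\env$ and
on $C$. Mutual information is non-negative and grows under refinement. This
proves the assertions about $J_v$, and (1) and (2) follow.

For (3), let $\delta^{[v]}$ be equal to $\delta_v$ on $\{v\in N\}$ and to a
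new symbol elsewhere. Put $\beta^{[v]}=(\beta,\delta^{[v]})$ and
\[
\Delta_v=H(\delta^{[v]}\mid\beta,\env)
=\E\big[\one_{v\in N}\big(\iota(\beta^{[v]})-\iota(\beta)\big)\big].
\]
By subadditivity,
$H(\beta^+\mid\env)\leq H(\beta\mid\env)+\sum_v\Delta_v$. The pairs
$(\beta^{[v]},(\beta^{[v^{-1}]})_v)$ and $(\beta,\beta_v)$ determine each
other, because $\beta$ determines $\delta$ and $N$. Moreover
$\one_{v\in N}=(\one_{v^{-1}\in N})_v$. Hence
\[
J_v(\beta^+,\beta^+_v)\geq
J_v\big(\beta^{[v]},(\beta^{[v^{-1}]})_v\big)
=J_v(\beta,\beta_v)+\Delta_v+\Delta_{v^{-1}}.
\]
So $\frac12\sum_vJ_v$ grows by at least $\sum_v\Delta_v$, which proves (3).
\end{proof}

\begin{lemma}\label{l:cont}
Let $\gamma^{(j)}$ and $\gamma$ be markings of invariant forests on the same
space, with values in one finite set. Suppose that the last coordinate of
each marking is the set of neighbours of $1$ in its forest. If
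$\gamma^{(j)}\to\gamma$ in probability, then
$\Phi(\gamma^{(j)})\to\Phi(\gamma)$.
\end{lemma}
\begin{proof}
Let $N(a)$ be the last coordinate of a value $a$, and let
$\phi(s)=-s\log s$. By invariance,
$\E[\one_{v\in N}\,\iota(\gamma_v)]=\E[\one_{v^{-1}\in N}\,\iota(\gamma)]$.
Substituting this in the definition of $\Phi$, we find
\begin{align*}
\Phi(\gamma)={}&\sum_a\big(1-|N(a)|\big)\,
\E\,\phi\big(\P(\gamma=a\mid\env)\big)\\
&+\frac12\sum_{a,b}\sum_{v\in N(a)}
\E\,\phi\big(\P(\gamma=a,\gamma_v=b\mid\env)\big),
\end{align*}
and likewise for $\gamma^{(j)}$. The sums are finite, the conditional
probabilities converge in $L^1$, and $\phi$ is continuous on $[0,1]$.
\end{proof}

\end{document}
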